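\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=0.95in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\CC{\mathcal{C}}
\def\DD{\mathcal{D}}
\def\GG{\mathcal{G}}
\def\OO{\mathcal{O}}
\def\eps{\varepsilon}
\def\GL{\operatorname{GL}}
\def\Diff{\operatorname{Diff}}
\def\Id{\operatorname{Id}}

\begin{document}

\title{On the homology action of smooth minimal diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct minimal volume preserving $C^\infty$ diffeomorphisms of closed manifolds which act on the first homology group with eigenvalues off the unit circle, and we determine, up to an identity block, all the matrices that occur. The construction combines approximation by conjugation with the holonomy of a flat torus bundle. We also give a real analytic minimal diffeomorphism with an eigenvalue off the unit circle in degree two.
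\end{abstract}

\maketitle

\section{Introduction}
A basic problem in topological dynamics is to decide which homotopy classes of self-maps of a closed connected manifold $N$ contain a \emph{minimal} diffeomorphism, that is, one whose orbits are all dense. The first invariant to look at is the automorphism
$$F_*:H_1(N,\Z)\to H_1(N,\Z).$$
An eigenvalue of modulus greater than one forces every map in the class to stretch curves exponentially, and such stretching tends to produce proper closed invariant sets. So one asks whether a minimal diffeomorphism must be \emph{quasi-unipotent} on homology, which means that all eigenvalues are roots of unity.

There is a classical restriction in this direction. Call $A\in\GL(d,\Z)$ \emph{admissible} if every irreducible factor over $\Q$ of its characteristic polynomial has a root on the unit circle. The action of a minimal homeomorphism on the first homology is always admissible, see Proposition \ref{obstruction}. This leaves undecided the factors with roots both on and off the circle, such as Salem polynomials. We show that there is no further restriction, even in the $C^\infty$ volume preserving category. Throughout, a volume is a smooth positive density.

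\begin{theorem}\label{main intro}
For $A\in\GL(d,\Z)$ the following are equivalent.
\begin{enumerate}
\item $A$ is admissible.
\item There is a minimal homeomorphism of a closed connected manifold $N$ which acts on $H_1(N,\Z)\cong\Z^d\oplus\Z^m$ by $A\oplus\Id$, for some $m\geq 0$.
\item There is a minimal volume preserving $C^\infty$ diffeomorphism of a closed aspherical manifold $N$ which acts on $H_1(N,\Z)\cong\Z^d\oplus\Z^m$ by $A\oplus\Id$, for some $m\geq 0$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor intro}
There is a minimal volume preserving $C^\infty$ diffeomorphism $F$ of a closed $18$-manifold such that $F_*$ has spectral radius greater than one on $H_1$. Every continuous map homotopic to $F$ has positive topological entropy.
\end{corollary}

Let us describe the mechanism. For admissible $A$ the neutral subspace of $A$ is dense in the torus $\T^d$, and small perturbations can push an orbit arbitrarily far along it. To push the orbit of $z$ into a given ball at a late time $n$, one has to know $A^nz$ long in advance. Reading this point directly from $z$ costs derivatives of order $r$ of size $\|A^n\|^r$, which is the main obstacle to $C^\infty$ regularity. We let the holonomy of a flat bundle with fibre $\T^d\times\T^d$ do the work. Parallel transport along one loop adds $z$ to the second coordinate $w$, and parallel transport along another loop applies $A$ to $w$ alone. Running backwards around the second loop once per iterate holds $w$ still while $z$ keeps moving, so that $w$ can be read as slowly as we please.

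In degree two hyperbolic eigenvalues can occur as well, and an explicit formula suffices.

\begin{theorem}\label{analytic intro}
There is a minimal volume preserving real analytic diffeomorphism of a closed $7$-manifold which acts on the second real cohomology with the eigenvalue $(3+\sqrt5)/2$.
\end{theorem}

By Yomdin's theorem \cite{Yo}, every $C^\infty$ map in this homotopy class has positive entropy.

We now review earlier work. Furstenberg \cite{Fu} found minimal analytic diffeomorphisms of $\T^2$ which are not uniquely ergodic. Building on the method of Anosov and Katok \cite{AK}, Fathi and Herman \cite{FH} produced minimal diffeomorphisms isotopic to the identity on closed connected manifolds with a locally free circle action, and Glasner and Weiss \cite{GW} produced minimal skew products. The Baire category scheme that we use, and the idea of sweeping a fibre by a slowly traversed path of maps, come from these papers.

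Minimality is known to be compatible with positive entropy. This was shown by Rees \cite{Re} for homeomorphisms of tori, see also B\'eguin, Crovisier and Le Roux \cite{BCL}, and by Herman \cite{He} for an analytic diffeomorphism of a $4$-manifold. The examples of Rees and Herman act unipotently on homology, so their entropy is not of homological origin.

The work closest to our question is that of dos Santos and Urz\'ua-Luz \cite{DU}. They prove that minimal homeomorphisms of $\T^n$ are quasi-unipotent on homology for $n\leq4$, and they leave the higher dimensional case open. More recently Deeley, Putnam and Strung \cite{DPS} constructed minimal diffeomorphisms with non-trivial actions of finite order on cohomology. We are not aware of a published minimal diffeomorphism of a closed manifold that fails to be quasi-unipotent on homology, in any degree.

\subsection*{Questions and further discussion}
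Our manifolds are not tori, and the non-commuting holonomies are essential to the proof. We do not know whether a minimal $C^\infty$ diffeomorphism of a torus must be quasi-unipotent on homology. We also do not know whether Corollary \ref{cor intro} has a real analytic version, since the proof uses functions that are constant on intervals. We have not tried to optimize the dimensions.

\subsection*{Outline of the paper}
Section \ref{sec2} contains the classical obstruction, the approximation scheme and three elementary lemmas. The examples are constructed in Section \ref{sec3}, see Theorems \ref{analytic} and \ref{main}.

\section{Generalities on minimal maps and approximation by conjugation}\label{sec2}
We write $\T=\R/\Z$. Orbits are always two-sided. We start with the obstruction, which is well known. Its proof uses the semiconjugacy of Franks \cite{Fr}; compare \cite{DU} for tori.

\begin{proposition}\label{obstruction}
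A minimal homeomorphism $F$ of a closed connected manifold $N$ acts on $H^1(N,\Z)$ by an admissible matrix.
\end{proposition}
\begin{proof}
Suppose that a monic irreducible factor $\Pi$ of the characteristic polynomial has no root on the unit circle. Then $\ker\Pi(F^*)$ is a non-zero lattice on which $F^*$ is a hyperbolic automorphism. A basis of this lattice defines a map $\pi:N\to\T^k$ which is not null-homotopic and satisfies $\pi\circ F=B\pi+u$, with $B\in\GL(k,\Z)$ hyperbolic and $u:N\to\R^k$ continuous. Split $u=u^++u^-$ into its unstable and stable parts and put
$$h=\sum_{n\geq0}B^{-n-1}u^+\circ F^n-\sum_{n\geq1}B^{n-1}u^-\circ F^{-n}.$$
Then $h\circ F-Bh=-u$, so $\pi+h$ intertwines $F$ and $B$. Its image is a connected minimal set of the expansive map $B$. By a theorem of Ma\~n\'e \cite{Mane}, a compact metric space with a minimal expansive homeomorphism is zero dimensional. So $\pi+h$ is constant, although it is homotopic to $\pi$. This is a contradiction.
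\end{proof}

Now let $N$ be a closed manifold with a volume, and equip $\Diff(N)$ with the $C^\infty$ topology. Let $\DD$ be the group of volume preserving diffeomorphisms which are isotopic to the identity. Given a continuous family $(M_\alpha)_{\alpha\in\T}$ of volume preserving diffeomorphisms, we put
$$\CC=\bigl\{HM_\alpha H^{-1}\,|\,H\in\DD,\ \alpha\in\T\bigr\}.$$
Its closure $\overline{\CC}$ in $\Diff(N)$ is a Baire space whose elements preserve the volume and are isotopic to $M_0$.

For $U\subset N$ open, let $\OO(U)$ be the set of diffeomorphisms all of whose orbits meet $U$. This set is open because $N$ is compact. We call $U$ \emph{unavoidable} if every $M_\alpha$ lies in the closure of $\CC\cap\OO(U)$. It is enough to check this for rational $\alpha$. A compact set is called unavoidable if all its open neighbourhoods are. For instance, $N$ is unavoidable.

\begin{lemma}\label{baire}
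If every point of $N$ is unavoidable, then $\overline{\CC}$ contains a minimal diffeomorphism.
\end{lemma}
\begin{proof}
Let $U$ be open and non-empty. For $H\in\DD$ the set $H^{-1}(U)$ is unavoidable, so $HM_\alpha H^{-1}$ lies in the closure of $\CC\cap\OO(U)$. Hence $\OO(U)\cap\overline{\CC}$ is open and dense in $\overline{\CC}$. Now intersect over a countable basis of open sets.
\end{proof}

The next lemma lets us shrink unavoidable sets one step at a time.

\begin{lemma}\label{transfer}
Let $U\subset N$ be open. Suppose that for every rational $\alpha$ there are $H_j\in\DD$, $\alpha_j\in\T$ and unavoidable compact sets $K_j$ such that
\begin{enumerate}
\item $H_jM_{\alpha_j}H_j^{-1}\to M_\alpha$ as $j\to\infty$,
\item for every $j$ and every $x\in K_j$ there is $n\in\Z$ with $H_jM_{\alpha_j}^n(x)\in U$.
\end{enumerate}
Then $U$ is unavoidable. In particular, if $H\in\DD$ commutes with all $M_\alpha$, then it maps unavoidable compact sets to unavoidable compact sets.
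\end{lemma}
\begin{proof}
Fix $j$. By compactness there are an integer $L$ and an open neighbourhood $V$ of $K_j$ such that
$$\overline V\subset\bigcup_{|n|\leq L}G^{-n}\bigl(H_j^{-1}(U)\bigr)$$
holds for $G=M_{\alpha_j}$, and hence for all $G$ close to $M_{\alpha_j}$. As $V$ is unavoidable, we may take such $G$ in $\CC\cap\OO(V)$ and arbitrarily close to $M_{\alpha_j}$. Then $H_jGH_j^{-1}\in\CC\cap\OO(U)$. So the closure of $\CC\cap\OO(U)$ contains $H_jM_{\alpha_j}H_j^{-1}$ for every $j$, and it contains $M_\alpha$ by (1). For the last assertion take $H_j=H$, $\alpha_j=\alpha$ and $n=0$.
\end{proof}

The times $n$ in condition (2) will be supplied by the following observation.

\begin{lemma}\label{timing}
Let $\alpha\in\T$ be rational, $\omega\in\T^s$, $J\subset\T$ a non-empty open interval and $W\subset\T^s$ a neighbourhood of $0$. If $\eps>0$ is small enough, then for every $\theta\in\T$ there is $n\geq0$ with $\theta+n(\alpha+\eps)\in J$ and $n\omega\in W$.
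\end{lemma}
\begin{proof}
Let $q\alpha=0$ with $q\geq1$. The non-negative multiples $n$ of $q$ with $n\omega\in W$ form an infinite sequence with gaps bounded by some $L$. Along this sequence $\theta+n(\alpha+\eps)=\theta+n\eps$ runs around $\T$ in steps of size at most $L\eps$. So it suffices that $L\eps$ be less than the length of $J$.
\end{proof}

We finish with two lemmas on the \emph{neutral subspace} $\mathcal N(B)\subset\R^k$ of a matrix $B$. This is the real subspace whose complexification is the sum of the generalized eigenspaces for the eigenvalues of modulus one.

\begin{lemma}\label{dense}
If $B\in\GL(k,\Z)$ is admissible, then some $e\in\mathcal N(B)$ generates a minimal linear flow on $\T^k$.
\end{lemma}
\begin{proof}
The rational covectors that vanish on $\mathcal N(B)$ form an invariant rational subspace, on which the transpose of $B$ has no eigenvalue of modulus one. By admissibility this subspace is zero. So each non-zero integer covector cuts out a proper subspace of $\mathcal N(B)$. Choose $e$ outside these countably many subspaces and apply Kronecker's theorem.
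\end{proof}

\begin{lemma}\label{slow}
Let $B\in\GL(k,\Z)$ and $\omega\in\T^s$ be such that every eigenvalue of $B$ of modulus one is the value at $\omega$ of a character of $\T^s$. Fix $e\in\mathcal N(B)$, an integer $q\geq1$, and open intervals $J'$, $J$ in $\T$ of length less than $1/q$ with $\overline{J'}\subset J$. Then for small $\eps>0$ and any $(\theta^*,\tau^*)\in J'\times\T^s$ there is a smooth map $\Delta:\T\times\T^s\to\R^k$ such that
\begin{enumerate}
\item $\Delta(\theta,\tau)$ is $1/q$-periodic in $\theta$ and vanishes for $\theta\notin J+\frac1q\Z$,
\item $\Delta(\theta^*,\tau^*)=e$,
\item for every $r$, the $C^r$ norm of $\Delta(\theta+\eps,\tau+\omega)-B\Delta(\theta,\tau)$ is at most $C_r\eps$, where $C_r$ does not depend on $\eps$, $\theta^*$ or $\tau^*$.
\end{enumerate}
\end{lemma}
\begin{proof}
The conditions are linear in $(e,\Delta)$ and we may take real parts at the end. So we work over $\mathbb C$ and assume that $e=\sum_{i=1}^lx_ie_i$ lies in a single Jordan chain, normalized by
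$$Be_i=\chi(\omega)(e_i+e_{i-1}),\qquad e_0=0,$$
where $\chi$ is a character. Let $\rho$ be a smooth function supported in $J$ and equal to $1$ near $\overline{J'}$. Viewing $J$ as an interval in $\R$, let $f$ be the $1/q$-periodic function supported in $J+\frac1q\Z$ which is given on $J$ by
$$f(\theta)=\rho(\theta)\sum_{i=1}^lx_i\binom{(\theta-\theta^*)/\eps}{i-1}.$$
Write $Df(\theta)=f(\theta+\eps)-f(\theta)$ and put
$$\Delta(\theta,\tau)=\chi(\tau-\tau^*)\sum_{i=1}^l(D^{i-1}f)(\theta)\,e_i.$$
For small $\eps$ condition (1) holds and $D^{i-1}f(\theta^*)=x_i$, which gives (2). Moreover
$$\Delta(\theta+\eps,\tau+\omega)-B\Delta(\theta,\tau)=\chi(\tau+\omega-\tau^*)\,(D^lf)(\theta)\,e_l.$$
Every $C^r$ norm of $f$ is $O(\eps^{1-l})$, uniformly in $\theta^*$, and $\|D^lf\|_{C^r}\leq\eps^l\|f\|_{C^{r+l}}$. This gives (3).
\end{proof}

\section{Eigenvalues on $H^2(N,\R)$ and on $H_1(N,\Z)$}\label{sec3}
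We first treat degree two. The example shows in a simple setting how motion in the base of a flat bundle can cancel the stretching of one factor of the fibre.

\begin{theorem}\label{analytic}
Let $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ and let $N$ be the quotient of $\T^2\times\R\times\T^2\times\T^2$ by
$$(x,t+1,z,w)\sim(x,t,Az,Aw).$$
Then $N$ has a minimal volume preserving real analytic diffeomorphism which acts on $H^2(N,\R)$ with the eigenvalue $\lambda=(3+\sqrt5)/2$.
\end{theorem}
\begin{proof}
By \cite{Fu} there is a minimal area preserving analytic diffeomorphism $f$ of $\T^2$ with two distinct ergodic probability measures $\mu_\pm$. Choose a real trigonometric polynomial $\varphi$ with
\begin{equation}\label{means}
\int\varphi\,d\mu_+>0,\qquad\int\varphi\,d\mu_-<-1.
\end{equation}
The matrix $A$ is positive definite, so its real powers are defined and positive definite. For $\xi,\eta\in\R^2$ the formula
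$$F(x,t,z,w)=\bigl(f(x),\ t+\varphi(x),\ z+A^{-t}\xi,\ A(w+A^{-t}\eta)\bigr)$$
defines a volume preserving analytic diffeomorphism of $N$. Scaling $\varphi,\xi,\eta$ to zero deforms it to $F_0(x,t,z,w)=(f(x),t,z,Aw)$. Let $\ell_\pm$ be non-zero linear forms with $\ell_\pm A=\lambda^{\pm1}\ell_\pm$. The closed form $\ell_-(dz)\wedge\ell_+(dw)$ descends to $N$. It is not exact on the fibre $\T^2\times\T^2$, and $F_0^*$ multiplies it by $\lambda$. So it remains to make $F$ minimal. We use two facts.

(a) Consider a homeomorphism of a compact fibre bundle which covers a minimal homeomorphism. Suppose that, for every point of one given fibre, the orbit closure contains some whole fibre. Then the map is minimal. Indeed, a non-empty closed invariant set meets the given fibre, so it contains all fibres over a dense orbit.

(b) Let $\Sigma_j$ be invertible real $k\times k$ matrices with $\|\Sigma_j^{-1}\|\to0$. Then for a residual set of $\xi\in\R^k$ the sequence $\Sigma_j\xi$ accumulates at every point of $\T^k$. Indeed, for a non-empty open $O\subset\T^k$ and any $j_0$, the set of $\xi$ with $\Sigma_j\xi\in O$ for some $j\geq j_0$ is open and dense.

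Put $t_n(x)=\sum_{i=0}^{n-1}\varphi(f^ix)$. Take any $x$ and a sequence $n_j\to\infty$ along which $(f^{n_j}x,t_{n_j}(x))$ converges in $\T^3$. Adding a constant $\beta$ to $\varphi$ adds $n_j\beta$ to $t_{n_j}$. By (a) and (b), a suitable small $\beta$ makes the map induced by $F$ on the $(x,t)$-torus minimal and keeps \eqref{means} true. We fix this choice of $\varphi$.

By Birkhoff's theorem and the minimality of $f$, for every $n_0$ the open sets
$$\{x\,|\,t_n(x)>0\text{ for some }n>n_0\},\qquad\{x\,|\,t_n(x)<-n\text{ for some }n>n_0\}$$
are dense. Fix $x$ in all of them and write $t_n=t_n(x)$. The sequences $t_n$ and $t_n+n$ have bounded increments and change sign infinitely often. So each has a bounded subsequence, and the smallest eigenvalues of
$$\Sigma_n=\sum_{i=0}^{n-1}A^{-t_i},\qquad\Sigma'_n=\sum_{i=0}^{n-1}A^{-t_i-i}$$
tend to infinity. We have
\begin{align*}
F^n(x,0,z,w)&=\bigl(f^nx,\ t_n,\ z+\Sigma_n\xi,\ A^n(w+\Sigma_n'\eta)\bigr)\\
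&\sim\bigl(f^nx,\ t_n+n,\ A^{-n}(z+\Sigma_n\xi),\ w+\Sigma_n'\eta\bigr).
\end{align*}
Choose a subsequence along which $(f^nx,t_n)$ converges in $\T^2\times\R$. The first line, together with (a) and (b), gives $\xi$ for which the map induced in the variables $(x,t,z)$ is minimal. Now take $z=0$ and a subsequence along which the first three entries of the second line converge. Then (a) and (b) give $\eta$ for which $F$ is minimal.
\end{proof}

We turn to degree one, where the stretching of $z$ can never be cancelled. From now on $A\in\GL(d,\Z)$ is a fixed admissible matrix. We write its eigenvalues of modulus one as $e^{\pm2\pi i\omega_1},\dots,e^{\pm2\pi i\omega_s}$ and put $\omega=(\omega_1,\dots,\omega_s)\in\T^s$.

Let $P$ be a closed oriented surface of genus two, with standard generators $a_1,b_1,a_2,b_2$ of $\pi_1(P,p_0)$. Let $E\to P$ be the flat bundle with fibre $E_{p_0}=\T^d\times\T^d$ whose holonomy is trivial along $b_1,b_2$ and is given by
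\begin{equation}\label{holonomy}
(z,w)\mapsto(z,Aw)\ \text{ along }a_1,\qquad(z,w)\mapsto(z,w+z)\ \text{ along }a_2.
\end{equation}
Both maps commute with $(z,w)\mapsto(Az,Aw)$. The latter therefore extends to a bundle automorphism $\widehat A$ of $E$ which covers the identity and commutes with parallel transport.

Choose an annulus $\T\times[-2,2]\subset P$ with coordinates $(\phi,r)$, core $a_1$ and $p_0=(0,0)$, and an area form on $P$ which equals $d\phi\wedge dr$ there. Together with Haar measure on the fibres it gives a volume on $E$. Any area preserving isotopy of $P$ lifts by parallel transport to a volume preserving isotopy of $E$ which commutes with $\widehat A$. Let $\Phi_t$ be the lift of the flow of $h(r)\partial_\phi$, where $h=1$ on $[-1,1]$ and $h$ is supported in $(-2,2)$.

Fix a small open disc $D\subset\{|r|<1\}$ around $p_0$ and use the flat trivialization $E|_D=D\times\T^d\times\T^d$. In time one each point of $D$ runs once around the annulus. So \eqref{holonomy} gives
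\begin{equation}\label{frozen}
\Phi_{-1}\widehat A\,(p,z,w)=(p,Az,w)\qquad\text{for }p\in D.
\end{equation}

Finally, choose open intervals $I_0,I_1\subset\T$, points $c_i\in I_i$ and a smooth function $v:\T\to\R$ with $v=0$ on $I_0$ and $v=-1$ on $I_1$. Our manifold and our family of maps are
\begin{gather*}
N=\T\times\T\times\T^s\times\T^{d+1}\times E,\\
M_\alpha(\theta,c,\tau,y,x)=\bigl(\theta+\alpha,\ c,\ \tau+\omega,\ y,\ \Phi_{v(c)}\widehat Ax\bigr).
\end{gather*}
The manifold $N$ is closed and aspherical of dimension $3d+s+5$, and each $M_\alpha$ preserves the product volume. The notions of Section \ref{sec2} will refer to this family.

\begin{lemma}\label{homology}
We have $H_1(N,\Z)\cong\Z^d\oplus\Z^{d+s+7}$, and $M_\alpha$ acts on it by $A\oplus\Id$.
\end{lemma}
\begin{proof}
The zero section gives $\pi_1(E)=\Z^{2d}\rtimes\pi_1(P)$. So $H_1(E,\Z)$ is the sum of $H_1(P,\Z)$ and the coinvariants of the holonomy on $\Z^{2d}$. By \eqref{holonomy} the coinvariants are the quotient by $0\oplus\Z^d$, and $\widehat A$ acts on them by $A$. It fixes the zero section pointwise. The claim follows because $M_\alpha$ is isotopic to $\Id\times\widehat A$.
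\end{proof}

We want to show that points are unavoidable. We first steer the variables
$$b=(c,\tau,y)\in\T^k,\qquad k=s+d+2.$$
Changing $c$ changes the speed of the flow $\Phi$, and the conjugacy has to compensate for this.

\begin{lemma}\label{steer}
Let $q\alpha=0$ with $q\geq1$, and let $\gamma:\R\to\R^k$ be smooth with support in $(-1,1)$. For $0<\eta<1/(4q)$ let $\psi:\T\to\R^k$ be the $1/q$-periodic map with $\psi(\theta)=\gamma(\theta/\eta)$ for $|\theta|\leq1/(2q)$. Then there is a smooth function $S:\T^2\to\R$, depending on $\eta$, with $S(0,\cdot)=0$ and such that the maps
$$H_{\eta,\eps}(\theta,b,x)=\bigl(\theta,\ b+\psi(\theta),\ \Phi_{S(\theta,c)/\eps}\,x\bigr)$$
belong to $\DD$ and satisfy
$$\lim_{\eta\to0}\ \lim_{\eps\to0}\ H_{\eta,\eps}M_{\alpha+\eps}H_{\eta,\eps}^{-1}=M_\alpha.$$
\end{lemma}
\begin{proof}
Denote the $c$-components of $\gamma$ and $\psi$ by $\gamma_1$ and $\psi_1$, and put
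$$u(c)=\int_{-1}^1\bigl(v(c+\gamma_1(t))-v(c)\bigr)\,dt.$$
Let $\beta$ be a smooth $1/q$-periodic function which vanishes for $|\theta|\leq1/(4q)$ and has integral one over a period. Neither $u$ nor $\beta$ depends on $\eta$. Define
$$S(\theta,c)=\int_0^\theta\bigl(v(c+\psi_1(t))-v(c)-\eta\,u(c)\beta(t)\bigr)\,dt.$$
The integrand has integral zero over a period, so $S$ is $1/q$-periodic in $\theta$. The map $H_{\eta,\eps}$ preserves the volume, and scaling $\psi$ and $S$ to zero joins it to the identity.

Write $\overline\omega=(0,\omega,0)\in\T^k$ and $\overline c=c-\psi_1(\theta)$. Since $\Phi$ commutes with $\widehat A$, the conjugated map is
$$(\theta,b,x)\mapsto\bigl(\theta+\alpha+\eps,\ b+\overline\omega+\psi(\theta+\eps)-\psi(\theta),\ \Phi_\sigma\widehat Ax\bigr),\qquad
\sigma=v(\overline c)+\frac{S(\theta+\eps,\overline c)-S(\theta,\overline c)}{\eps}.$$
As $\eps\to0$, the function $\sigma$ converges in $C^\infty$ to $v(c)-\eta\,u(\overline c)\beta(\theta)$. This equals $v(c)-\eta\,u(c)\beta(\theta)$, because $\psi$ vanishes on the support of $\beta$. The last function converges in $C^\infty$ to $v(c)$ as $\eta\to0$.
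\end{proof}

\begin{corollary}\label{base}
\leavevmode
\begin{enumerate}
\item The set $\{\theta=0,\ b=0\}\cong E$ is unavoidable.
\item If a compact subset of $\{\theta=0\}$ is unavoidable, then so is every translate of it in the variable $b$.
\end{enumerate}
\end{corollary}
\begin{proof}
We apply Lemma \ref{transfer} to the maps of Lemma \ref{steer}, with $\eta\to0$ and with $\eps$ small enough in terms of $\eta$.

For (1) take $K_j=N$, and let the given neighbourhood contain $\{|\theta|<\delta,\ |b|<3\delta\}$. Choose $\gamma$ with $\delta$-dense image in $\T^k$. There are finitely many non-empty open intervals $J_i\subset(-1,1)$ such that for every $b\in\T^k$ one of them satisfies $|b+\gamma(t)|<2\delta$ for all $t\in J_i$. Let $\eta<\delta$ and let $\eps$ be small. Given $(\theta,b,x)$ and the corresponding $i$, Lemma \ref{timing} gives $n$ with $\theta+n(\alpha+\eps)\in\eta J_i$ and $|n\omega|<\delta$. Then $H_{\eta,\eps}M_{\alpha+\eps}^n(\theta,b,x)$ lies in the given neighbourhood.

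For (2) take for $K_j$ the given set, and let $\gamma(0)$ represent the given translation. Since $S(0,\cdot)=0$, the map $H_{\eta,\eps}$ agrees with this translation on $\{\theta=0\}$. So we can take $n=0$.
\end{proof}

Put $X=\T^{d+1}\times E$. We call a compact set $K\subset X$ unavoidable if $\{(0,c,0)\}\times K\subset N$ is unavoidable. By Corollary \ref{base} this does not depend on $c$, and $\{0\}\times E$ is unavoidable. The independence of $c$ lets us switch freely between the two maps
$$T_0=\Id\times\widehat A,\qquad T_1=\Id\times\Phi_{-1}\widehat A,$$
by which $M_\alpha$ acts on $X$ for $c\in I_0$ and $c\in I_1$, respectively. Let $\GG_i$ be the group of diffeomorphisms of $X$ that can be joined to the identity by a smooth path of volume preserving diffeomorphisms commuting with $T_i$. We fix smooth functions $\kappa_i:\T\to[0,1]$ supported in $I_i$ with $\kappa_i(c_i)=1$.

\begin{lemma}\label{sweep}
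Let $i\in\{0,1\}$ and let $K\subset X$ be compact and unavoidable.
\begin{enumerate}
\item For every $Q\in\GG_i$ the set $Q(K)$ is unavoidable.
\item Let $K'\subset X$ be compact. Suppose that for every open neighbourhood $V$ of $K'$, the set $K$ is covered by finitely many $T_i$-invariant compact sets, each of which is mapped into $V$ by some element of $\GG_i$. Then $K'$ is unavoidable.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $(Q_t)_{t\in[0,1]}$ be a smooth path in $\GG_i$ with $Q_0=\Id$, and let $\mu:\T\to[0,1]$ be smooth. The map
$$H(\theta,c,\tau,\xi)=\bigl(\theta,c,\tau,Q_{\kappa_i(c)\mu(\theta)}(\xi)\bigr),\qquad\xi\in X,$$
belongs to $\DD$. It commutes with $M_\alpha$ whenever $\mu$ is invariant under the rotation by $\alpha$. Taking $Q_1=Q$ and $\mu=1$, we get (1) from the last assertion of Lemma \ref{transfer}.

For (2), let $q\alpha=0$ with $q\geq1$. An open neighbourhood $U$ of $\{(0,c_i,0)\}\times K'$ contains a set $J\times\{c_i\}\times W\times V$, with $J$, $W$, $V$ open neighbourhoods of $0$, $0$, $K'$. Let $L_1,\dots,L_m$ be the invariant compact sets given for $V$. Choose the path $(Q_t)$ to pass through the corresponding elements of $\GG_i$, and choose $\mu$ to be $1/q$-periodic with $\mu(J)=[0,1]$. Then $HM_{\alpha+\eps}H^{-1}\to M_\alpha$ as $\eps\to0$.

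For each $l$ there is a non-empty open interval $J_l\subset J$ with $Q_{\mu(\theta)}(L_l)\subset V$ for all $\theta\in J_l$. For small $\eps$, Lemma \ref{timing} gives $n$ with $\theta_n:=n(\alpha+\eps)\in J_l$ and $n\omega\in W$. For $\xi\in L_l$ we obtain
$$HM_{\alpha+\eps}^n(0,c_i,0,\xi)=\bigl(\theta_n,\ c_i,\ n\omega,\ Q_{\mu(\theta_n)}(T_i^n\xi)\bigr)\in U.$$
So Lemma \ref{transfer} applies.
\end{proof}

The next proposition is where both holonomies in \eqref{holonomy} enter. Fix a smooth function $\nu:P\to[0,1]$ supported in $D$ with $\nu(p_0)=1$.

\begin{proposition}\label{graphs}
For every smooth map $g:\T^d\to\R^{d+1}$ the set
$$\Gamma_g=\bigl\{(y,p,z,w)\,|\,y=g(z),\ p=p_0,\ w=z\bigr\}\subset X$$
is unavoidable.
\end{proposition}
\begin{proof}
We start from the unavoidable set $\{0\}\times E$. The lifts of area preserving isotopies of $P$ belong to $\GG_0$. Such isotopies move any point along any prescribed smooth path. By compactness, given a neighbourhood of $p_0$, we can cover $P$ by finitely many closed discs, each of which is moved into that neighbourhood by such an isotopy. The parts of $\{0\}\times E$ over these discs are $T_0$-invariant. So $\{0\}\times E_{p_0}$ is unavoidable by Lemma \ref{sweep}(2).

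By \eqref{frozen}, for every $a\in\R^d$ the map
$$(y,p,z,w)\mapsto(y,p,z,w+\nu(p)a),$$
extended by the identity, belongs to $\GG_1$. Cover $\{0\}\times E_{p_0}$ by finitely many sets $\{(0,p_0)\}\times\T^d\times L$, where $L$ is a small closed ball. These sets are $T_1$-invariant, and the above maps move them close to
$$\Gamma=\{(0,p_0,z,0)\,|\,z\in\T^d\}.$$
So $\Gamma$ is unavoidable by Lemma \ref{sweep}(2).

Next lift an area preserving isotopy which carries $p_0$ once around $a_2$. By \eqref{holonomy}, the resulting element of $\GG_0$ maps $\Gamma$ to the diagonal $\Gamma_0=\{(0,p_0,z,z)\,|\,z\in\T^d\}$. Finally, by \eqref{frozen} again, the map
$$(y,p,z,w)\mapsto(y+\nu(p)g(w),p,z,w),$$
extended by the identity, belongs to $\GG_1$. It maps $\Gamma_0$ to $\Gamma_g$. Two applications of Lemma \ref{sweep}(1) finish the proof.
\end{proof}

No bound on the derivatives of $g$ is needed in Proposition \ref{graphs}. So in the next proof we may choose $g$ after the conjugacy and the hitting times have been fixed.

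\begin{proposition}\label{points}
Every point of $N$ is unavoidable.
\end{proposition}
\begin{proof}
Rotations of $\theta$ commute with all $M_\alpha$, and elements of $\GG_0$ carry $E_{p_0}$ onto every other fibre. In view of Corollary \ref{base}(2) and Lemma \ref{sweep}(1), it is enough to treat the points
$$(\theta,c,\tau,y,p,\zeta)=(0,c_1,0,0,p_0,\zeta_*),\qquad\zeta_*\in\T^{2d},$$
where we write $\zeta=(z,w)$. Let $U$ be an open neighbourhood of such a point and let $q\alpha=0$ with $q\geq1$. Then $U$ contains a set
$$J\times\{c_1\}\times W\times[0,\delta]^{d+1}\times\{p_0\}\times O,$$
where $J$ is an open interval of length less than $1/q$, $W$ is a neighbourhood of $0$, $0<\delta<1$, and $O\subset\T^{2d}$ is open and non-empty.

The matrix $B=A\oplus\Id\in\GL(2d,\Z)$ is admissible. By Lemma \ref{dense}, compactness and rescaling, there is $e\in\mathcal N(B)$ such that
\begin{equation}\label{hit}
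\text{for every }\zeta\in\T^{2d}\text{ there is }t\in[0,\delta]\text{ with }\zeta+te\in O.
\end{equation}

\emph{The conjugacy.} Choose disjoint open intervals $J_0,\dots,J_d\subset J$ and non-empty open intervals $J_j'$ with $\overline{J_j'}\subset J_j$. For small $\eps>0$, Lemma \ref{timing} gives integers $n_0,\dots,n_d$ such that
$$\theta_j:=n_j(\alpha+\eps)\in J_j',\qquad\tau_j:=n_j\omega\in W.$$
Let $\Delta_j$ be the map given by Lemma \ref{slow} for $B$, $e$, the intervals $J_j'\subset J_j$ and the point $(\theta_j,\tau_j)$. Then $\Delta_j(\theta_j,\tau_j)=e$. Since $J$ is shorter than $1/q$, we also have $\Delta_l(\theta_j,\tau_j)=0$ for $l\neq j$. Let $\ell:\T\to\R$ be smooth with $\ell(t)=t$ on $[0,\delta]$. Write $y=(y_0,\dots,y_d)$ and define $H_\eps\in\DD$ by
$$\zeta\mapsto\zeta+\kappa_1(c)\,\nu(p)\sum_{j=0}^d\ell(y_j)\,\Delta_j(\theta,\tau)$$
on the set $\Omega=\{c\in I_1,\ p\in D\}$, with the other variables unchanged, and by the identity outside $\Omega$.

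By \eqref{frozen}, the map $M_{\alpha+\eps}$ preserves $\Omega$. On $\Omega$ it fixes $c$, $y$, $p$ and acts on $\zeta$ by $B$. Hence $H_\eps M_{\alpha+\eps}H_\eps^{-1}$ differs from $M_{\alpha+\eps}$ only by the term
$$\kappa_1(c)\,\nu(p)\sum_{j=0}^d\ell(y_j)\bigl(\Delta_j(\theta+\eps,\tau+\omega)-B\Delta_j(\theta,\tau)\bigr)$$
in the $\zeta$-component. By Lemma \ref{slow}(3) we get $H_\eps M_{\alpha+\eps}H_\eps^{-1}\to M_\alpha$ as $\eps\to0$. Moreover, for $y\in[0,\delta]^{d+1}$ and $z\in\T^d$ we have
\begin{equation}\label{orbit}
H_\eps M_{\alpha+\eps}^{n_j}\bigl(0,c_1,0,y,p_0,(z,z)\bigr)=\bigl(\theta_j,\ c_1,\ \tau_j,\ y,\ p_0,\ (A^{n_j}z,z)+y_je\bigr).
\end{equation}

\emph{The unavoidable set.} Fix $\eps$. By \eqref{hit}, for each $j$ the open sets
$$O_{j,t}=\bigl\{z\in\T^d\,|\,(A^{n_j}z,z)+te\in O\bigr\},\qquad t\in[0,\delta],$$
cover $\T^d$. Triangulate $\T^d$ and let $Z_j$ be the union of the closed stars, in the second barycentric subdivision, of the barycentres of the $j$-simplices. For fixed $j$ these stars are pairwise disjoint, and $\T^d=Z_0\cup\dots\cup Z_d$. If the triangulation is fine enough, then each star in $Z_j$ lies in some $O_{j,t}$. Choose a smooth function $g_j:\T^d\to[0,\delta]$ which is constant on each of these stars, with such a $t$ as its value, and put $g=(g_0,\dots,g_d)$.

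Every $z\in\T^d$ lies in some $Z_j$. For this $j$ and for $y=g(z)$, the point \eqref{orbit} lies in $U$. The set $\{(0,c_1,0)\}\times\Gamma_g$ is unavoidable by Proposition \ref{graphs}. Letting $\eps\to0$, we conclude from Lemma \ref{transfer} that $U$ is unavoidable.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
Let $A\in\GL(d,\Z)$ be admissible. Then the closed aspherical manifold $N$ above, of dimension $3d+s+5$, has a minimal volume preserving $C^\infty$ diffeomorphism which acts on $H_1(N,\Z)$ by $A\oplus\Id$.
\end{theorem}
\begin{proof}
By Proposition \ref{points} and Lemma \ref{baire}, the space $\overline{\CC}$ contains a minimal diffeomorphism. It preserves the volume and is isotopic to $M_0$. So its action on $H_1(N,\Z)$ is given by Lemma \ref{homology}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main intro}]
Theorem \ref{main} shows that (1) implies (3), and clearly (3) implies (2). The actions on $H_1$ and $H^1$ have the same characteristic polynomial, so (2) implies (1) by Proposition \ref{obstruction}.
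\end{proof}

\begin{proof}[Proof of Corollary \ref{cor intro}]
Let $A$ be the companion matrix of the irreducible polynomial $x^4-x^3-x^2-x+1$. Its roots satisfy $x+x^{-1}=(1\pm\sqrt{13})/2$. So two of them are complex conjugates on the unit circle, and one is a real number $\lambda>1$. Apply Theorem \ref{main} with $d=4$ and $s=1$. By Manning's theorem \cite{Man}, the topological entropy of a continuous self-map of a closed manifold is at least the logarithm of its spectral radius on $H_1$. Hence every continuous map in the resulting homotopy class has entropy at least $\log\lambda$.
\end{proof}

\end{document}
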